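\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Trd}{\operatorname{Trd}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\example}{\medskip\noindent{\bf Example. }}

\title{On the reduced norm of $p$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the $p$-part of Suslin's conjecture on the vanishing of $SK_1$ for
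all fields $F$ of characteristic $p$ with $[F:F^p]\leq p^2$, for example for
function fields of surfaces over perfect fields. There is no restriction on
the index or the exponent. We also show that over these fields the Rost
invariant detects the reduced norms of every $p$-algebra.
\end{abstract}

\section{Introduction}
The reduced norm of a central simple algebra $A$ over a field $F$ is a
homomorphism $\Nrd:K_1(A)\to F^\times$. Its kernel is the reduced Whitehead
group $SK_1(A)$. For infinite $F$, this is the group of elements of reduced
norm one modulo the commutator subgroup of $A^\times$. Together with the cup
product with the Brauer class of $A$, the reduced norm forms a complex
\begin{equation}\label{complex}
0\to K_1(A)\xrightarrow{\ \Nrd\ }F^\times
\xrightarrow{\ \cup[A]\ }H^3(F,\Q/\Z(2)).
\end{equation}
If the index of $A$ is square-free, then \eqref{complex} is exact. This is
due to Wang \cite{wang} at $K_1(A)$, and to Merkurjev and Suslin \cite{ms} at
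$F^\times$, with the part at the characteristic supplied by Gille
\cite{gille}. In general exactness fails at both places
\cite{platonov, merk1}. Platonov's algebras with $SK_1(A)\neq0$ live over
fields of cohomological dimension at least four, whereas $SK_1$ vanishes in
dimension at most two \cite{yan, suslin1}. For the dimension in between,
Suslin \cite{suslin3} made the following

\begin{conjecture}\label{conj}
If $F$ has cohomological dimension at most three, then $SK_1(A)=0$ for every
central simple algebra $A$ over $F$.
\end{conjecture}

This paper is concerned with $p$-algebras, i.e.\ algebras of $p$-power index
over fields of characteristic $p$. For them the relevant dimension is Kato's
$p$-dimension \cite{kk}, because the Galois cohomological $p$-dimension is
always at most one. If $[F:F^p]=p^r$, then $r$ is called the $p$-rank of $F$,
and the $p$-dimension is $r$ or $r+1$. Thus the conjecture applies to
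$p$-algebras over every field of $p$-rank at most two. If $k$ is a perfect
field, these fields include the function fields of surfaces over $k$, the
function fields of curves over $k((t))$, and the finite extensions of
$k((x,y))$ and of $k((x))((y))$. Our main result is

\begin{theorem}\label{main}
Let $F$ be a field of characteristic $p$ with $[F:F^p]\leq p^2$, and let $A$
be a $p$-algebra over $F$. Then \eqref{complex} is exact, i.e.

a) An element $u\in F^\times$ is a reduced norm from $A$ if and only if
$(u)\cup[A]=0$.

b) We have $SK_1(A)=0$.
\end{theorem}

Both statements fail for suitable fields of $p$-rank three. The theorem does
not cover all of Conjecture \ref{conj}. We say nothing about algebras of
index prime to the characteristic, nor about fields whose $p$-rank and
$p$-dimension both equal three, such as function fields of threefolds over
an algebraically closed field.

Conjecture \ref{conj} was proved for algebras of index four by Rost and
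Merkurjev \cite{merk1, merk2}; see \cite[\S17]{kmrt} and \cite{wouters} for
characteristic two. For other indices which are not square-free, the results
we know of concern special fields. Complete and henselian fields are studied
in \cite{kato1, soman, matsukawa}. Over function fields of $p$-adic curves,
Bhaskhar \cite{bhaskhar} proved the vanishing of $SK_1$ for a class of
algebras of prime exponent, and Parimala, Preeti and Suresh \cite{pps} proved
exactness of \eqref{complex} at $F^\times$. The last two papers require the
index to be prime to the residue characteristic. As far as we know, Theorem
\ref{main}b) is new already for a tensor product of two cyclic algebras of
odd degree $p$ over $\F_p(x,y)$.

Our proof uses no local-global principle. It rests on the fact that in
$p$-rank two, the norm along a purely inseparable extension is bijective on
$K_2$. As a consequence, the relation $(u)\cup[A]=0$ passes from $u$ to its
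$p$-power roots. For a), we multiply $u$ by a reduced norm in such a way that
adjoining a root of the product lowers the exponent of $A$. This comes down
to solving homogeneous equations of degrees prime to $p$, with fewer
equations than unknowns. Passing to extensions of degree prime to $p$ in
order to solve equations between differential forms is an idea of Kato
\cite{kato2}, see also \cite[\S2]{bk}.

For b), we follow Wang and Yanchevskii in writing an element of $SK_1(A)$ as
a transfer from a field over which $A$ is simpler. We join the element to $1$
by a polynomial path $x(t)$ in $A$, and apply a) to the $p$-th root of
$\Nrd x(t)$. The field generated by this root specializes at both ends of the
path to an extension $F(v^{1/p})$, and we can prescribe $v$ by choosing the
tangent vectors of the path. This shows that the transfer on $SK_1$ is
surjective for every finite purely inseparable extension, and one of these
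extensions splits $A$.

\medskip
Notation: From now on all fields have characteristic $p$. We write $A_R$ for
$A\otimes_FR$, and $\Nrd(A)\subseteq F^\times$ for the group of reduced
norms. For an abelian group $M$, we denote by ${}_pM$ the subgroup killed by
$p$, and by $M\{p\}$ the $p$-primary torsion subgroup. Recall that the
$p$-rank does not change under finite extensions, and that a $p$-basis
remains a $p$-basis in a separable algebraic extension.

\section{Reduced norms}
Let $A$ be a central simple algebra over $F$. The following properties can be
found in \cite{draxl} and \cite{gs}. The groups $SK_1(A)$ and
$F^\times/\Nrd(A)$ depend only on the Brauer class of $A$, and are killed by
its index. For a finite extension $L/F$, restriction of scalars defines a
transfer $N:K_1(A_L)\to K_1(A)$. Its composition with $K_1(A)\to K_1(A_L)$ is
multiplication by $[L:F]$, and
\begin{equation}\label{nrdn}
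\Nrd\circ N=N_{L/F}\circ\Nrd .
\end{equation}
In particular, norms from splitting fields are reduced norms. If $q$ is a
power of $p$ and $q[A]=0$, then $A$ is split by $F^{1/q}$, because the
Frobenius acts on the Brauer group as multiplication by $p$. Finally, the
reduced trace $\Trd:A\to F$ is surjective, and for $a\in A$ we have
\begin{equation}\label{trd}
\Nrd(1+at)\equiv 1+\Trd(a)t \mod t^2 .
\end{equation}

\begin{lemma}\label{notp}
If $F$ is not perfect, then $\Nrd(A)$ is not contained in $F^p$.
\end{lemma}

\begin{proof}
Choose $a$ with $\Trd(a)\notin F^p$, and an $F^p$-linear map $\pi:F\to F^p$
with $\pi(1)=0$ and $\pi(\Trd(a))=1$. Applying $\pi$ to the coefficients of
$\Nrd(1+at)$ gives a non-zero polynomial by \eqref{trd}. The field $F^p$ is
infinite, so it contains an element $c$ which is not a root of this
polynomial. Then $\Nrd(1+ac)\notin F^p$.
\end{proof}

The next lemma is well known. Part c) is Platonov's stability theorem
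\cite{platonov}.

\begin{lemma}\label{spec}
Let $\OO$ be a discrete valuation ring containing $F$, with fraction field
$L$ and residue field $\kappa$.

a) An element of $K_1(A_L)$ whose reduced norm lies in $\OO^\times$ comes
from $K_1(A_\OO)$.

b) If $\kappa=F$, then $K_1(A_\OO)\to K_1(A_L)$ is injective.

c) For a variable $\tau$, the map $SK_1(A)\to SK_1(A_{F(\tau)})$ is
bijective.
\end{lemma}

\begin{proof}
Consider the localization sequence \cite{quillen}
$$K_1(A_\kappa)\to K_1(A_\OO)\to K_1(A_L)\xrightarrow{\ \partial\ }
K_0(A_\kappa).$$
The group $K_1(A_L)$ is generated by the elements $y\in A_\OO$ which are
invertible in $A_L$. For these, $\partial y$ is the class of $A_\OO/A_\OO y$,
an $\OO$-module of length $\deg(A)\cdot\ord\Nrd(y)$. The length is injective
on $K_0(A_\kappa)\cong\Z$, so $\partial$ and $\ord\circ\Nrd$ have the same
kernel. This proves a).

If $\kappa=F$, then every $A_\kappa$-module $M$ has the functorial resolution
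$0\to M\otimes_F\OO\to M\otimes_F\OO\to M\to0$ given by a uniformizer. By
additivity, the first map of the sequence is zero, which gives b).

Injectivity in c) follows from b) for the local ring at $\tau=0$. By the
proof of a), an element of $SK_1(A_{F(\tau)})$ has trivial boundary at every
closed point of the affine line. Hence it comes from
$K_1(A[\tau])\cong K_1(A)$, and its preimage has reduced norm one.
\end{proof}

\section{Galois cohomology in characteristic $p$}
Let $F_s$ be a separable closure of $F$, with Galois group $G$. For $n=1,2$
we put
$$H^{n+1}(F)=H^2(G,K_n(F_s))\{p\}.$$
Then $H^2(F)=\Br(F)\{p\}$, and $H^3(F)$ is the $p$-primary part of
$H^3(F,\Q/\Z(2))$, see Merkurjev's contribution to \cite{gms}. For
$u\in F^\times$ and $\alpha\in H^2(F)$, the class $(u)\cup\alpha\in H^3(F)$
is the image of $\alpha$ under the map induced by
$\{u,-\}:F_s^\times\to K_2(F_s)$.

Let us recall why \eqref{complex} is a complex for a $p$-algebra $A$. We can
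assume that $F$ is infinite. Every element of $A^\times$ is then a product of
two elements with separable reduced characteristic polynomial, since these
form a dense open set. Hence every reduced norm is a product of norms from
separable splitting fields, and the projection formula gives
\begin{equation}\label{iscomplex}
(u)\cup[A]=0\qquad\text{for }u\in\Nrd(A).
\end{equation}

We use two theorems on the $K$-theory of a field $L$ of characteristic $p$,
both for $n=1,2$. First, $K_n(L)$ has no $p$-torsion \cite{suslin2}. Second,
by the theorem of Bloch, Gabber and Kato \cite[\S2]{bk}, the sequence
\begin{equation}\label{bgk}
0\to K_n(L)/p\xrightarrow{\ \dlog\ }\Omega^n_L\xrightarrow{\ \wp\ }
\Omega^n_L/d\Omega^{n-1}_L
\end{equation}
is exact. Here $\wp$ is the additive map which sends
$w\dlog v_1\wedge\cdots\wedge\dlog v_n$ to
$(w^p-w)\dlog v_1\wedge\cdots\wedge\dlog v_n$.

\subsection{Differential forms}
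For $L=F_s$ the map $\wp$ is surjective. Its source and target are obtained
from the corresponding groups for $F$ by tensoring with $F_s^p$ over $F^p$,
so they have no higher Galois cohomology. Therefore
$$H^0(G,K_n(F_s)/p)=K_n(F)/p,\qquad H^1(G,K_n(F_s)/p)=\coker\wp_F .$$
The first equality shows that the torsion group $H^1(G,K_n(F_s))$ has no
$p$-torsion, hence is $p$-divisible. The second one then gives Kato's
description \cite{kato2}
\begin{equation}\label{forms}
{}_pH^{n+1}(F)\cong
\coker\big(\wp:\Omega^n_F\to\Omega^n_F/d\Omega^{n-1}_F\big).
\end{equation}
It is compatible with field extensions, and the cup product with $(u)$
corresponds to the wedge product with $\dlog u$. We write
$[w,v)\in{}_p\Br(F)$ for the class of $w\dlog v$. This symbol is additive in
$w$ and multiplicative in $v$, and satisfies $[w^p,v)=[w,v)$ and $[v,v)=0$.

If $u,v$ is a $p$-basis of $F$, we denote by $F_+$ the $F^p$-subspace of $F$
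spanned by the monomials $u^iv^j$ with $0\leq i,j<p$ and $(i,j)\neq(0,0)$.

\begin{lemma}\label{symbols}
a) If $u,v$ is a $p$-basis of $F$, then every element of ${}_p\Br(F)$ is of
the form $[w,v)+[w',u)$.

b) If $u,v$ is a $p$-basis of $F$ and $(u)\cup[w,v)=0$, then
$[w,v)=[w_0,v)$ for some $w_0\in F_+$.

c) Let $F$ be arbitrary, $v\in F^\times$ and $y\in F$. If $q$ is a power of
$p$ and $0<j<q$, then $[v^jy^q,v)=0$.
\end{lemma}

\begin{proof}
Part a) holds because $\dlog u$ and $\dlog v$ form a basis of $\Omega^1_F$.
For b), put $\omega=\dlog u\wedge\dlog v$. Then $\Omega^2_F=F\omega$ and
$d\Omega^1_F=F_+\omega$. By \eqref{forms}, the hypothesis means that
$w=z^p-z+w_0$ with $z\in F$ and $w_0\in F_+$.

For c) we can assume $y\neq0$. Write $j=p^aj'$ with $j'$ prime to $p$, and
put $f=v^{j'}y^{q/p^a}$. Then $[v^jy^q,v)=[f^{p^a},v)=[f,v)$. Since $q/p^a$
is divisible by $p$, we have $j'[f,v)=[f,f)=0$.
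\end{proof}

\subsection{Inseparable extensions}
The following is the $K$-theoretic form of the classical fact that the trace
of the Frobenius on forms of top degree is the Cartier operator, compare
\cite{kato1}.

\begin{proposition}\label{insep}
Let $F$ have $p$-rank two, and let $F'/F$ be a finite purely inseparable
extension of degree $q$.

a) The norm $N:K_2(F')\to K_2(F)$ is bijective.

b) For $y\in F'^\times$ and $\alpha\in H^2(F)$, we have
$(y)\cup\alpha_{F'}=0$ in $H^3(F')$ if and only if $(y^q)\cup\alpha=0$ in
$H^3(F)$.
\end{proposition}

\begin{proof}
a) First let $F'=F^{1/p}$. Let $i:K_2(F)\to K_2(F')$ be induced by the
inclusion, and let $\varphi:K_2(F')\to K_2(F)$ be induced by the isomorphism
of fields $x\mapsto x^p$. As the extension is purely inseparable of degree
$p^2$, both $N\circ i$ and $i\circ N$ are multiplication by $p^2$. In
particular $i$ is injective, because $K_2(F)$ has no $p$-torsion. On the
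other hand, $i\varphi\{x,x'\}=\{x^p,x'^p\}=p^2\{x,x'\}$. Hence $N=\varphi$ is
bijective.

In general we can assume that $q=p$, so that
$F\subseteq F'\subseteq F^{1/p}\subseteq F'^{1/p}$. In the sequence of norms
$$K_2(F'^{1/p})\to K_2(F^{1/p})\to K_2(F')\to K_2(F),$$
both compositions of two consecutive maps are bijective by the first case.
Hence all three maps are bijective.

b) The field $F'_s=F'\otimes_FF_s$ is a separable closure of $F'$ with Galois
group $G$. By a), the norm $K_2(F'_s)\to K_2(F_s)$ is an isomorphism of
$G$-modules, so it induces an isomorphism $H^3(F')\cong H^3(F)$. For
$f\in F_s^\times$ the projection formula gives $N\{y,f\}=\{y^q,f\}$. Hence
this isomorphism sends $(y)\cup\alpha_{F'}$ to $(y^q)\cup\alpha$.
\end{proof}

\section{The image of the reduced norm}
We need a standard consequence of B\'ezout's theorem, see
\cite[Ch.~13]{fulton}.

\begin{lemma}\label{bezout}
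Let $P_1,\ldots,P_r$ be homogeneous polynomials in $n>r$ variables over a
field $k$, of degrees $d_1,\ldots,d_r$ prime to $p$. Then they have a
non-trivial common zero in a finite extension of $k$ of degree prime to $p$.
\end{lemma}

\begin{proof}
Adding linear forms, we can assume that $r=n-1$. The $P_i$ define a section
of the bundle $\bigoplus\OO(d_i)$ on ${\mathbb P}^r_k$. Its localized top
Chern class \cite[\S14.1]{fulton} is a zero-cycle class of degree $\prod d_i$
on the scheme of common zeros. Hence this scheme has a closed point of degree
prime to $p$.
\end{proof}

The next proposition is the main step. The power $q$ has to be arbitrary,
although $\beta$ is killed by $p$: we will need $e$ to be a reduced norm from
an algebra of exponent $q$.

\begin{proposition}\label{key}
Let $u,v$ be a $p$-basis of $F$, let $\beta=[w,v)$ satisfy $(u)\cup\beta=0$,
and let $q>1$ be a power of $p$. Then there are a finite extension $L/F$ of
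degree prime to $p$ and an element $e\in L^q(v)^\times$ such that $\beta$
vanishes over $L\big((u/e)^{1/q}\big)$.
\end{proposition}

\begin{proof}
By Lemma \ref{symbols}b) we can assume that $w\in F_+$. The monomials
$u^iv^j$ with $0\leq i,j<q$ form a basis of $F$ over $F^q$. Since
$F^p=F^q(u^p,v^p)$, the subspace $F_+$ is spanned by those monomials for
which $i$ and $j$ are not both divisible by $p$. Thus we can write
$$w=\sum_{i=0}^{q-1}u^ie_i,\qquad e_i\in F^q(v),$$
where for $p\mid i$ the element $e_i$ lies in the $F^q$-span of the $v^j$
with $p\nmid j$.

For a finite separable extension $L/F$, let $\lambda:L^q(v)\to L^q$ be the
coefficient of $1$ with respect to the basis $1,v,\ldots,v^{q-1}$. We claim
that there are an extension $L$ of degree prime to $p$ and a non-zero element
$e=\sum_{j=0}^{q-1}x_jv^j$, with $x_j\in L^q$, such that
\begin{equation}\label{system}
\lambda(e^ie_i)=0\qquad\text{for }0\leq i<q .
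\end{equation}
If $p\mid i$, then \eqref{system} holds for every $e$. Indeed, $e^i$ lies in
$L^q(v^p)$, so $e^ie_i$ lies in the span of the $v^j$ with $p\nmid j$. If
$p\nmid i$, then $\lambda(e^ie_i)$ is a homogeneous polynomial of degree $i$
in $x_0,\ldots,x_{q-1}$, with coefficients in $F^q$ independent of $L$. These
are $q-q/p$ forms of degree prime to $p$ in $q$ variables. By Lemma
\ref{bezout}, they have a non-trivial common zero in an extension $k$ of
$F^q$ of degree prime to $p$. Then $L=k^{1/q}$ is an extension of $F$ of the
same degree, in particular separable, and $L^q=k$. This proves the claim.

Put $u'=u/e$. By \eqref{system} there are elements $z_{ij}\in L$ with
$$w=\sum_{i=0}^{q-1}u'^i\,e^ie_i
=\sum_{i=0}^{q-1}\sum_{j=1}^{q-1}u'^iv^jz_{ij}^q .$$
In $L(u'^{1/q})$ this takes the form $w=\sum_{j=1}^{q-1}v^jy_j^q$, and we
conclude by Lemma \ref{symbols}c).
\end{proof}

\begin{theorem}\label{image}
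Let $F$ have $p$-rank at most two, let $A$ be a $p$-algebra over $F$, and let
$u\in F^\times$. If $(u)\cup[A]=0$, then $u\in\Nrd(A)$.
\end{theorem}

\begin{proof}
Let $q$ be a power of $p$ with $q[A]=0$, so that $F^{1/q}$ splits $A$. If the
$p$-rank is at most one, then every element of $F$ is a norm from $F^{1/q}$,
and we are done. For $p$-rank two we argue by induction on $q$, for all
fields at once. The case $q=1$ is trivial, so assume $q>1$.

We are free to replace the pair $(F,u)$ by any of the following pairs,
extending scalars in $A$ accordingly:
\begin{enumerate}
\item[(i)] $(F,ue)$, for $e\in\Nrd(A)$;
\item[(ii)] $(L,u)$, for a finite extension $L/F$ of degree prime to $p$;
\item[(iii)] $(F(u^{1/q}),u^{1/q})$, if $u\notin F^p$.
\end{enumerate}
Indeed, the new pair satisfies the hypothesis: by \eqref{iscomplex} in (i),
trivially in (ii), and by Proposition \ref{insep}b) in (iii). Moreover, the
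conclusion for the new pair implies the conclusion for $(F,u)$. This is clear
in (i), and follows from \eqref{nrdn} in (ii) and (iii), where in (ii) we use
that $F^\times/\Nrd(A)$ is killed by a power of $p$.

By Lemma \ref{notp} and (i) we can assume that $u\notin F^p$. Choose $v$ such
that $u,v$ is a $p$-basis. Then $A$ is split by
$F^{1/q}=F(u^{1/q},v^{1/q})$, and by Lemma \ref{symbols}a) the class
$\beta=(q/p)[A]$ is of the form $[w,v)+[w',u)$. Over $F(u^{1/q})$ the second
summand vanishes, and $u^{1/q},v$ is a $p$-basis. Hence after applying (iii)
we have a $p$-basis $u,v$ of $F$ such that
$$A\text{ is split by }F(v^{1/q}),\qquad \beta=[w,v).$$

Since $(u)\cup\beta=0$, we can apply Proposition \ref{key}, and by (ii) we
can assume that $L=F$. We obtain $e\in F^q(v)^\times$ such that $\beta$
vanishes over $F((u/e)^{1/q})$. The element $e$ is the norm of $e^{1/q}$ from
the splitting field $F(v^{1/q})$, so $e\in\Nrd(A)$. Furthermore
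$u/e\notin F^p$, because $e\in F^p(v)$ and $u\notin F^p(v)$. We can therefore
replace $u$ by $u/e$ using (i), and then apply (iii). Over the resulting
field we have $(q/p)[A]=0$, and the induction hypothesis applies.
\end{proof}

Together with \eqref{iscomplex}, this proves Theorem \ref{main}a). In the
next section we only use the following consequence, which does not mention
cohomology.

\begin{corollary}\label{root}
Let $F$ have $p$-rank two and let $A$ be a $p$-algebra over $F$. If
$u\in\Nrd(A)$ and $u\notin F^p$, then $u^{1/p}$ is a reduced norm from
$A_{F(u^{1/p})}$.
\end{corollary}

\begin{proof}
Combine \eqref{iscomplex}, Proposition \ref{insep}b) and Theorem \ref{image}.
\end{proof}

\section{The kernel of the reduced norm}

\begin{proposition}\label{surj}
Let $F$ have $p$-rank two, let $A$ be a $p$-algebra over $F$, and let
$K=F(v^{1/p})$ for some $v\in F\setminus F^p$. Then the transfer
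$N:SK_1(A_K)\to SK_1(A)$ is surjective.
\end{proposition}

\begin{proof}
We write $K_1$ multiplicatively. Let $x\in A^\times$ have reduced norm one,
and choose $a\in A$ with $\Trd(a)=v$. By the Chinese remainder theorem there
is a polynomial $x(t)\in A[t]$ with
$$x(t)\equiv1+at\mod t^2,\qquad x(t)\equiv x\cdot(1+a(t-1))\mod(t-1)^2.$$
By \eqref{trd}, its reduced norm $u=\Nrd x(t)\in F[t]$ satisfies
\begin{equation}\label{ends}
u\equiv1+v(t-c)\mod(t-c)^2\qquad\text{for }c=0,1.
\end{equation}

The field $F(t)$ has $p$-rank three, but
$F_\infty=\bigcup_nF(t^{1/p^n})$ has $p$-rank two, because
$F_\infty^p=\bigcup_nF^p(t^{1/p^n})$. The polynomial $u$ has a coefficient
outside of $F^p$, so $u\notin F_\infty^p$. By Corollary \ref{root},
$u^{1/p}$ is a reduced norm over $F_\infty(u^{1/p})$, hence already at a
finite level. Thus there is an $n\geq1$ such that, with
$$\tau=t^{1/p^n},\qquad L=F(\tau)(u^{1/p}),$$
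we have $u^{1/p}=\Nrd(y)$ for some $y\in K_1(A_L)$. By \eqref{nrdn}, the
transfer $N(y)\in K_1(A_{F(\tau)})$ has reduced norm $u$. Lemma \ref{spec}c)
now gives an element $\xi\in SK_1(A)$ with
\begin{equation}\label{generic}
[x(t)]=\xi\cdot N(y)\qquad\text{in }K_1(A_{F(\tau)}).
\end{equation}

We specialize this equation at $\tau=c$, for $c=0,1$. Let $\OO$ be the local
ring of $F[\tau]$ at $\tau=c$, and put
$$z=\frac{u^{1/p}-1}{(\tau-c)^{p^{n-1}}}\in L,\qquad \OO'=\OO[z].$$
Since $(\tau-c)^{p^n}=t-c$, we have $z^p=(u-1)/(t-c)$. By \eqref{ends} this
is an element of $\OO$ with residue $v$. Hence $\OO'$ is free of rank $p$
over $\OO$, and
$$\OO'/(\tau-c)\OO'=F[Z]/(Z^p-v)=K.$$
It follows that $\OO'$ is a discrete valuation ring with fraction field $L$
and residue field $K$, and that $u^{1/p}=1+z(\tau-c)^{p^{n-1}}$ is a unit of
$\OO'$ with residue $1$.

By Lemma \ref{spec}a), $y$ lifts to an element
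$\tilde y\in K_1(A_{\OO'})$. Its reduced norm is $u^{1/p}$, so its reduction
$y_c\in K_1(A_K)$ lies in $SK_1(A_K)$. As $\OO'$ is free over $\OO$, there is
a transfer $N:K_1(A_{\OO'})\to K_1(A_\OO)$, which commutes with base change
to $F(\tau)$ and to the residue field $F$. The element $x(t)$ is a unit of
$A_\OO$, and by Lemma \ref{spec}b) the equation \eqref{generic} implies
$[x(t)]=\xi\cdot N(\tilde y)$ in $K_1(A_\OO)$. Reducing modulo $\tau-c$, we
get
$$[x(c)]=\xi\cdot N(y_c)\qquad\text{in }K_1(A).$$
Since $x(0)=1$ and $x(1)=x$, this gives $[x]=N(y_1y_0^{-1})$.
\end{proof}

\begin{theorem}\label{kernel}
If $F$ has $p$-rank at most two, then $SK_1(A)=0$ for every $p$-algebra $A$
over $F$.
\end{theorem}

\begin{proof}
By Lemma \ref{spec}c) we can adjoin variables, and assume that the $p$-rank
is two. Choose a power $q$ of $p$ such that $F^{1/q}$ splits $A$. The
extension $F^{1/q}/F$ is a finite tower of purely inseparable extensions of
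degree $p$ between fields of $p$-rank two. By Proposition \ref{surj},
$SK_1(A)$ is a quotient of $SK_1(A_{F^{1/q}})=0$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\example
Neither part of Theorem \ref{main} extends to all fields of $p$-rank three.
Let $L_1$ and $L_2$ be two distinct cyclic extensions of degree $p$ of a
field $k$, and consider the division algebra
$D=(L_1/k,x)\otimes(L_2/k,y)$ of index $p^2$ and exponent $p$ over
$k((x))((y))$. For $k=\F_p((t))$, Platonov's formula \cite{platonov, draxl}
gives
$$SK_1(D)\cong\Br(L_1L_2/k)\big/\big(\Br(L_1/k)+\Br(L_2/k)\big)\cong\Z/p.$$
For $k$ perfect, extend scalars to $k((x))((y))((z))$. Then
$(z^p)\cup[D]=0$. But $z^p$ is not a reduced norm, because the $z$-adic
valuation of every reduced norm is divisible by $p^2$.

\section{Applications}

\begin{corollary}
Let $F$ have $p$-rank at most two.

a) For every central simple algebra $A$ over $F$, the group $K_1(A)$ has no
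$p$-torsion.

b) If $D$ is a central division algebra of $p$-power index over $F$ and
$n\geq2$, then every matrix in $GL_n(D)$ of reduced norm one is a product of
elementary matrices. In other words, the Kneser--Tits problem has a positive
answer for $SL_n(D)$.
\end{corollary}

\begin{proof}
a) Since $F^\times$ has no $p$-torsion, it suffices to consider $SK_1(A)$.
There is a finite extension $L/F$ of degree prime to $p$ such that $A_L$ is a
$p$-algebra. By Theorem \ref{kernel} and the transfer, $SK_1(A)$ is killed by
$[L:F]$.

b) The Dieudonn\'e determinant identifies the quotient of $SL_n(D)$ by its
elementary subgroup with $SK_1(D)$.
\end{proof}

\begin{corollary}
Let $F$ have $p$-rank at most two, and let $A$ be a $p$-algebra over $F$. Let
$F_1,\ldots,F_r$ be the completions of $F$ at pairwise inequivalent
non-trivial absolute values. Then $SL_1(A)$ is dense in
$\prod_iSL_1(A_{F_i})$.
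\end{corollary}

\begin{proof}
The span over $F_i^p$ of a basis of $F$ over $F^p$ is dense in $F_i$. It is
also closed, being of finite dimension over the complete field $F_i^p$. Hence
$F_i$ has $p$-rank at most two. By Theorem \ref{kernel}, every element of
$\prod_iSL_1(A_{F_i})$ is a product of commutators in
$\prod_iA_{F_i}^\times$. It remains to approximate the entries of these
commutators by elements of $A^\times$, using weak approximation for $F$.
\end{proof}

\end{document}
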